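\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}

\title{Near Optimal Private Spectral Approximation over Finite Universes\\
via Dual Matrix Multiplicative Weight Update}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an $(\epsilon,\delta)$-differentially private algorithm for approximating a sum of $n$ positive semidefinite $d\times d$ matrices, each of norm at most one and taken from a known universe of size $N$.
It runs in time polynomial in $n$, $d$ and $N$, and outputs a synthetic dataset that is accurate in every direction up to a $1\pm\gamma$ factor and an additive $\tilde O(1/\gamma\epsilon)$.
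The dependence on $n$, $d$ and $N$ is only polylogarithmic.
Such a guarantee was known for diagonal matrices, whereas the previous bounds for general universes were polynomial in $d$ or in $n$, even in rank one.
Further, we show that the error is optimal up to logarithmic factors, and that it must grow with $\log N$.
Finally, we give an inefficient variant that is $\epsilon$-differentially private and has additive error $\tilde O(1/\gamma^2\epsilon)$.
\end{abstract}

\section{Introduction}

Many analyses of sensitive data see the data only through a sum of positive semidefinite matrices, one for each individual.
Covariance matrices, least squares objectives, graph Laplacians and tables of counts are all of this form.
A single approximation of the sum, released under differential privacy~\cite{DMNS06}, therefore serves many purposes, provided that it is accurate in every direction.

However, such accuracy is expensive in high dimension.
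If each record is an arbitrary unit vector in $\R^d$, the spectral error of the Gaussian mechanism is $\tilde O(\sqrt d/\epsilon)$~\cite{DTTZ14}, and this cannot be improved in general.
Blocki et al.~\cite{BBDS12} avoid the dimension by allowing a small relative error, but only for directions fixed in advance.
For linear queries, the standard way around the dimension is to assume that records come from a finite universe, and to pay for the logarithm of its size~\cite{BLR13,HR10}.
For unit vectors, the projection mechanism~\cite{NTZ13} then has error $\tilde O(\sqrt{n/\epsilon})$ on $n$ records.
This may still exceed every eigenvalue of the sum.

Relative error is known to help in two structured cases.
Ghazi et al.~\cite{PREM} answer any family of counting queries up to a $1\pm\gamma$ factor and a polylogarithmic additive error; this is the case of diagonal matrices.
Applying their result to a net of directions brings back a polynomial in $d$.
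For graphs, Eli\'a\v{s} et al.~\cite{EKK26} recently approximated all cuts in polynomial time with an additive error nearly linear in the number of vertices, answering a question from~\cite{EKKL20}.
Both results rely on a distinguished basis.
\emph{Is polylogarithmic additive error possible, in all directions, for an arbitrary finite universe of matrices?}

\medskip
\textbf{Our contributions.}
Our first result answers this question affirmatively (Sec.~\ref{sec:algorithm}).
Let $U$ be a universe of size $N$, with a public $d\times d$ matrix $0\preceq W_x\preceq I$ for each $x\in U$.
A dataset is a histogram $A$ of at most $n$ records.
For $B\in\R^U$, let $\Sigma(B)=\sum_x B_xW_x$.
We say that a matrix $\hat\Sigma$ is a \emph{$(\gamma,\lambda)$-approximation} if
\[
(1-\gamma)\Sigma(A)-\lambda I\;\preceq\;\hat\Sigma\;\preceq\;(1+\gamma)\Sigma(A)+\lambda I~.
\]

\begin{theorem}\label{thm:algorithm}
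Let $\epsilon\in(0,1]$ and $\gamma,\delta,\beta\in(0,\frac12]$.
For any universe, there is an $(\epsilon,\delta)$-differentially private algorithm that outputs $B\in\R^U_{\ge0}$ such that, with probability at least $1-\beta$, $\Sigma(B)$ is a $(\gamma,\lambda)$-approximation with
\[
\lambda=O\Big(\frac{1}{\gamma\epsilon}\log^4\frac{nNd}{\gamma\delta\beta}\Big)~.
\]
Its running time is polynomial in $n,N,d,1/\gamma,1/\epsilon$ and $\log(1/\delta\beta)$.
\end{theorem}

The matrices may have any rank, and they need not be sparse or commute.
If they have rank one, we may restrict to their span, so $d\le N$ and the ambient dimension disappears.
For example, consider least squares on a finite domain with records $(\varphi,y)$, where $\|\varphi\|^2+y^2\le1$ and $\varphi$ may be a feature vector of any kernel.
The total squared loss $\ell_A(\theta)$ is the quadratic form of $\Sigma(A)$ at $(\theta,-1)$.
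Hence, the minimizer $\hat\theta$ of $\ell_B(\theta)+\lambda\|\theta\|^2$ satisfies
\[
(1-\gamma)\,\ell_A(\hat\theta)\le(1+\gamma)\,\ell_A(\theta)+2\lambda(1+\|\theta\|^2)\qquad\text{for all }\theta~.
\]
In other words, privacy costs a $1+O(\gamma)$ factor and a polylogarithmic ridge penalty.
Specializing instead to diagonal matrices, or to the edges of an unweighted graph, recovers the guarantees of~\cite{PREM} and~\cite{EKK26} up to logarithmic factors.

Our starting point is the private dual multiplicative weight method of Huang and Zhu~\cite{HZ18} for packing problems.
They keep public prices for the constraints, let the private data respond only to the current prices, and update the prices multiplicatively from a noisy version of the response.
We do the same with a public price \emph{matrix} $Z$, under which record $x$ costs $\ip{Z}{W_x}$.
The response to $Z$ is an estimate of $\Sigma(A)$ together with an error bar $Y$.
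The error bar is valid in every direction, but it is only required to be cheap at the prices $Z$.

There are two technical challenges.
The first is to compute the response without adding noise to a $d\times d$ matrix.
We group the records by cost, fit each group by an entropy regularized convex program, and release a Poisson sample of the solution.
The solution is so stable that the sampling alone provides privacy (Lemma~\ref{lem:stable}).
The second is that $Y$ may be huge in directions that are currently cheap, so the updates have unbounded width.
Truncation, which controls the width in~\cite{HZ18}, would make the error bar invalid.
Instead, we combine error bars by a matrix geometric mean, which preserves validity and needs no bound on the width (Lemma~\ref{lem:phase}).

Next, we show that the error in Theorem~\ref{thm:algorithm} is optimal up to logarithmic factors, already in rank one (Sec.~\ref{sec:hardness}).

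\begin{theorem}\label{thm:hardness}
There is a constant $c>0$ with the following property.
Let $\epsilon\le1$, $\gamma\le\frac1{50}$, $k\ge4$ and $2^{-ck}\le\delta\le(\epsilon/k)^2$.
There are a universe of $N=\lceil\gamma^{-2}\rceil2^k$ rank one matrices with $d=O(k/\gamma^2)$, and a size $n=O(k/\gamma^2\epsilon)$, such that any $(\epsilon,\delta)$-differentially private algorithm that outputs a $(\gamma,\lambda)$-approximation with probability at least $\frac{49}{50}$ has
\[
\lambda=\Omega\Big(\frac{\sqrt{k\ln(1/\delta)}}{\gamma\epsilon}\Big)~.
\]
\end{theorem}

In particular, a factor $\sqrt{\log N}$ is necessary, so some restriction on the universe cannot be avoided.
We do not determine the right power of the logarithm.

Finally, we turn to pure differential privacy, for which the additive error in~\cite{PREM} is polynomial in $n$ even for counting queries.
A different way of responding to the prices removes this dependence (Sec.~\ref{sec:pure}).

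\begin{theorem}\label{thm:pure}
In the setting of Theorem~\ref{thm:algorithm}, there is an $\epsilon$-differentially private algorithm with the same guarantee for
$\lambda=O\big(\frac1{\gamma^2\epsilon}\log^8\frac{nNd}{\gamma\beta}\big)$.
\end{theorem}

This algorithm is not efficient, and we leave it open whether an efficient one exists.
Table~\ref{tab:compare} compares the approaches.

\begin{table}[t]
\centering
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Matrices & Additive error & $\epsilon$-DP & Time poly$(n,N,d)$\\ \hline
Gaussian mechanism~\cite{DTTZ14} & rank one & $\tilde O(\sqrt d)$ & No & Yes\\ \hline
Projection mechanism~\cite{NTZ13} & rank one & $\tilde O(\sqrt n)$ & No & Yes\\ \hline
PREM~\cite{PREM} & diagonal & polylogarithmic & No & Yes\\ \hline
Theorem~\ref{thm:algorithm} & arbitrary & polylogarithmic & No & Yes\\ \hline
Theorem~\ref{thm:pure} & arbitrary & polylogarithmic & Yes & No\\ \hline
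\end{tabular}
\caption{Spectral error for constant $\epsilon$ and $\gamma$. The first two rows have no relative error, and the first does not need a finite universe.}
\label{tab:compare}
\end{table}

\medskip
\textbf{Other related work.}
Private graph approximation is studied in~\cite{BBDS12,EKKL20,ACD25,FLP26,EKK26,LM26}.
Drawing a private sample from the solution of a regularized program is an idea of~\cite{EKKL20}, where the sample is Gaussian and its covariance solves a log-determinant regularized program.
The same kind of program is used in~\cite{EKK26} to certify accuracy on all cuts.
We regularize with entropies and sample records rather than directions, which lets us handle matrices of high rank.
Another line of work avoids the dimension in private PCA by assuming that the input is incoherent~\cite{HR13,DN25}; we assume nothing about the dataset.

We also borrow several standard ideas: matrix multiplicative weights~\cite{AK07}, stability of strongly convex minimizers~\cite{CMS11}, composition through moments of the privacy loss~\cite{ACG16}, and repeated halving of a ridge term~\cite{KLMMS14}.
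That geometric means preserve matrix bounds of the kind we use is known in matrix analysis; see Ando~\cite{Ando16}.

\section{Preliminaries}

\subsection{The approximation problem and its dual}

All matrices are real and symmetric.
We write $\ip XY=\tr XY$, and $\pm D\preceq Y$ means $-Y\preceq D\preceq Y$.
If $Y\succ0$, this is equivalent to $\|Y^{-1/2}DY^{-1/2}\|\le1$.
For a nonnegative vector $B$, let $|B|=\sum_xB_x$.
Throughout,
\[
\Lambda=\Big\lceil\log_2\frac{nNd}{\gamma\delta\beta}\Big\rceil+10~,\qquad
J=\lceil\log_2n\rceil~,\qquad \rho=\frac{\gamma}{800}~.
\]

We seek $B\ge0$ with $\pm(\Sigma(B)-\Sigma(A))\preceq\gamma\Sigma(A)+\lambda I$.
The dual variable of a semidefinite constraint is a matrix $Z\succeq0$, which we normalize to have trace one and call a \emph{price matrix}.
The \emph{cost} of $x$ is $\ip Z{W_x}\in[0,1]$.
The data will respond to a price matrix in the following form.

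\begin{definition}
A pair $(C,Y)$ with $Y\succ0$ is a \emph{$\xi$-certificate} for $Z$ if
\[
\pm(\Sigma(A)-C)\preceq Y-I\qquad\text{and}\qquad \ip ZY\le16\big(\rho\ip Z{\Sigma(A)}+\xi\big)~.
\]
\end{definition}

We use the following trace inequalities.

\begin{fact}\label{fact}
Let $X,X'\succ0$, let $G,G'$ be symmetric, and let $p\ge1$.
\begin{enumerate}
\item (Klein; see~\cite{Car10}) $\ip X{\log X-\log X'}\ge\tr X-\tr X'$.
\item (Golden--Thompson; see~\cite{Car10}) $\tr e^{G+G'}\le\ip{e^G}{e^{G'}}$.
\item (Lieb--Thirring~\cite{LT76}) $\tr(XX'X)^p\le\tr(X^pX'^pX^p)$.
\item (Tropp~\cite[Lemma 3.4]{Tro12}) For finitely many independent random symmetric matrices $G_i$, we have $\E\tr\exp(\sum_iG_i)\le\tr\exp(\sum_i\log\E e^{G_i})$.
\end{enumerate}
\end{fact}

\subsection{Differential privacy}

Datasets are vectors $A\in\mathbb Z_{\ge0}^U$ with $|A|\le n$, where $n$ is public.
Two datasets are neighbors if one is obtained from the other by adding a record.

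\begin{definition}[Differential privacy~\cite{DMNS06}]
An algorithm $\mathcal M$ is $(\epsilon,\delta)$-differentially private if
$\Pr[\mathcal M(A)\in\mathcal S]\le e^\epsilon\Pr[\mathcal M(A')\in\mathcal S]+\delta$
for all neighbors $A,A'$ and all events $\mathcal S$.
It is $\epsilon$-differentially private if this holds with $\delta=0$.
\end{definition}

Privacy is preserved by post-processing, and the parameters of $\epsilon$-private algorithms add up under adaptive composition.

\begin{lemma}[Exponential mechanism~\cite{MT07}]\label{lem:em}
If each $r_A(g)$ changes by at most $1$ between neighbors, then sampling $g$ with probability proportional to $\exp(-\epsilon\,r_A(g)/2)$ is $\epsilon$-differentially private.
\end{lemma}

For $m\in\R^U_{\ge0}$ and $w>0$, a \emph{$w$-sample} of $m$ is a random vector $\hat m$ whose entries $\hat m_x/w$ are independent Poisson variables with means $m_x/w$.

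\section{Private dual matrix multiplicative weight algorithm}
\label{sec:algorithm}

Algorithm~\ref{alg:main} maintains the prices, and accesses the dataset only through an oracle that returns certificates.
It works in phases.
In phase $j$, it measures errors relative to a public matrix $S$ that approximates $\Sigma(A)+\mu_jI$ within a constant factor, where $\mu_j$ halves after every phase.
The matrix $P_t$ bounds the current relative error, and its large directions get high prices.
If all matrices commute and $S=I$, the update is simply $P_{t+1}=P_t^{1-1/\Lambda}Y_t^{1/\Lambda}$.
There are $(J+1)\Lambda^2\le\Lambda^3$ oracle calls in total.

\begin{algorithm}[t]
\caption{Private dual matrix multiplicative weight update}
\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{input:} an oracle for $\xi$-certificates, where $\xi\ge1$.
\STATE \textbf{parameters:} ridge terms $\mu_j=2^{J-j}\xi/\rho$; initial matrix $S=2\mu_0I$.
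\FOR{$j=0,\dots,J$}
\STATE Let $P_0=I$.
\FOR{$t=0,\dots,\Lambda^2-1$}
\STATE Post the price matrix $Z_t\propto S^{-1/2}P_t^{\Lambda-1}S^{-1/2}$, and get $(C_t,Y_t)$ from the oracle.
\STATE Let $R_t=P_t^{-1/2}S^{-1/2}Y_tS^{-1/2}P_t^{-1/2}$ and $P_{t+1}=P_t^{1/2}R_t^{1/\Lambda}P_t^{1/2}$.
\ENDFOR
\STATE\label{line:sdp} Find $B\in[0,n+1]^U$ with $\Sigma(B)\preceq S$ and $\pm(\Sigma(B)-C_t)\preceq Y_t$ for all $t$. If none is found, let $B=0$.
\STATE Let $S=2\Sigma(B)+\mu_jI$.
\ENDFOR
\STATE \textbf{output:} $B$.
\end{algorithmic}
\end{algorithm}

Given $Z$, the oracle partitions the universe into $J+1\le\Lambda$ \emph{cost classes}.
For $0\le i<J$, class $i$ contains the records with cost in $(2^{-i-1},2^{-i}]$, and class $J$ contains the rest.
The partition is public.
Within each class, the oracle looks for a synthetic dataset $\pi$, and for a small auxiliary dataset $\nu$ that covers the error of $\pi$.

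\begin{definition}
Let $V$ be a class, and let $A_V$ be the restriction of $A$ to $V$.
Nonnegative vectors $\pi,\nu$ supported on $V$ are an \emph{$(h,z)$-fit} of $V$ if
\[
\pm\big(\Sigma(A_V)-\Sigma(\pi)\big)\preceq\Sigma(\nu)+hI\qquad\text{and}\qquad|\nu|\le\rho|A_V|+z~.
\]
\end{definition}

To find a fit, we minimize the following function over $\pi,\nu\in\R^V_{\ge0}$:
\begin{equation}\label{eq:F}
F(\pi,\nu)=H(\pi)+H(\nu)+\tau|\nu|+\tfrac1d\tr e^{\eta M_+}+\tfrac1d\tr e^{\eta M_-}~,
\end{equation}
where
\[
M_\pm=\pm\big(\Sigma(A_V)-\Sigma(\pi)\big)-\Sigma(\nu)~,\qquad
H(m)=\textstyle\sum_{x\in V}\big(m_x\ln(Nm_x)-m_x+\frac1N\big)~.
\]
The oracle is presented as Algorithm~\ref{alg:oracle}.

\begin{algorithm}[t]
\caption{Certificate oracle}
\label{alg:oracle}
\begin{algorithmic}[1]
\STATE \textbf{input:} dataset $A$; price matrix $Z$.
\STATE \textbf{parameters:} $\tau=\frac\Lambda\rho$; \ $\eta=\frac{\rho\epsilon}{8\Lambda^2}$; \ $w=\frac{6\Lambda^3}\epsilon$; \ $\xi=\frac{16\Lambda^4}{\rho\epsilon}$.
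\STATE Minimize \eqref{eq:F} in every cost class, and concatenate the minimizers into $\pi,\nu\in\R^U_{\ge0}$.
\STATE Draw independent $w$-samples $\hat\pi$ of $\pi$ and $\hat\nu$ of $\nu$.
\STATE \textbf{output:} $C=\Sigma(\hat\pi)$ and $Y=2\Sigma(\hat\nu)+2\rho\Sigma(\hat\pi)+6\xi I$.
\end{algorithmic}
\end{algorithm}

The function $F$ is strictly convex and coercive, and the slope of $H$ tends to $-\infty$ as a coordinate tends to $0$.
So the minimizer is unique and positive.
Its dual variables are
\[
X_\pm=\tfrac\eta d\,e^{\eta M_\pm}~,\qquad q^\pm_x=\ip{X_\pm}{W_x}\ge0~,
\]
and setting the gradient to zero gives, for all $x\in V$,
\begin{equation}\label{eq:kkt}
\ln(N\pi_x)=q_x^+-q_x^-~,\qquad\ln(N\nu_x)=q_x^++q_x^--\tau~.
\end{equation}

\begin{lemma}\label{lem:fit}
The minimizer of $F$ is a $(2\Lambda/\eta,1)$-fit of $V$. Further, $q_x^++q_x^-\le2\tau$ for all $x\in V$.
\end{lemma}

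\begin{proof}
All five terms of $F$ are nonnegative, and the minimum is at most
\[
F(A_V,0)\le|A_V|\ln(nN)+4\le\Lambda(|A_V|+1)~.
\]
The third term gives $|\nu|\le\rho(|A_V|+1)$.
The last two give $\tr e^{\eta M_\pm}\le d\Lambda(n+1)\le e^{2\Lambda}$, so $M_\pm\preceq(2\Lambda/\eta)I$.
Finally, $\nu_x\le|\nu|\le n$, and \eqref{eq:kkt} yields $q_x^++q_x^-\le\tau+\ln(nN)\le2\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:algorithm} (privacy)}

Let $s=2\Lambda/\epsilon$, and note that $4\tau\eta=1/s$.
We need two technical lemmas, whose proofs are in Appendix~\ref{sec:missing}.
The first is a form of the data processing inequality for quantum relative entropy.

\begin{lemma}\label{lem:entropy}
Let $X,X'\succ0$ and $0\preceq W\preceq I$. Let $q=\ip XW$ and $q'=\ip{X'}W$. Then
\[
(q'-q)^2\le\max\{q,q'\}\cdot\ip{X'-X}{\log X'-\log X}~.
\]
\end{lemma}

Call two positive vectors $m,m'$ \emph{close} if
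\[
\max_x\Big|\ln\frac{m'_x}{m_x}\Big|\le\frac1s\qquad\text{and}\qquad\sum_x(m_x'-m_x)\ln\frac{m'_x}{m_x}\le\frac1s~.
\]
This relation is symmetric.

\begin{lemma}\label{lem:poisson}
Let $Q,Q'$ be the distributions of $w$-samples of two close vectors. Then
$\E_{\hat m\sim Q}\big[(Q(\hat m)/Q'(\hat m))^s\big]\le e^{3s/w}$.
\end{lemma}

The next lemma is the heart of the privacy analysis.

\begin{lemma}\label{lem:stable}
Fix $Z$. The vectors $(\pi,\nu)$ and $(\pi',\nu')$ that Algorithm~\ref{alg:oracle} computes on neighboring datasets are close.
\end{lemma}

\begin{proof}
Suppose $A'$ is $A$ with an extra record $y$.
Only the class $V$ containing $y$ is affected, so we restrict to it.
We use dots for differences, e.g., $\dot\pi=\pi'-\pi$.
Define
\[
K_1=\sum_{x\in V}\Big(\dot\pi_x\ln\frac{\pi'_x}{\pi_x}+\dot\nu_x\ln\frac{\nu'_x}{\nu_x}\Big)~,\qquad
K_2=\sum_{\pm}\ip{\dot X_\pm}{\log X'_\pm-\log X_\pm}~,
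\]
and $\Delta=\max_{x\in V}(|\dot q^+_x|+|\dot q^-_x|)$.
Clearly $K_1\ge0$, and each of the two terms of $K_2$ is nonnegative by Fact~\ref{fact}(1).
By \eqref{eq:kkt},
\[
K_1=\ip{\dot X_+}{\Sigma(\dot\nu+\dot\pi)}+\ip{\dot X_-}{\Sigma(\dot\nu-\dot\pi)}~.
\]
Since $\log X'_\pm-\log X_\pm=\eta\dot M_\pm$, we also have
\[
K_2/\eta=\ip{\dot X_+}{W_y-\Sigma(\dot\nu+\dot\pi)}+\ip{\dot X_-}{-W_y-\Sigma(\dot\nu-\dot\pi)}~.
\]
Adding the two identities gives
\begin{equation}\label{eq:stable}
K_1+K_2/\eta=\dot q^+_y-\dot q_y^-\le\Delta~.
\end{equation}
On the other hand, Lemmas~\ref{lem:fit} and~\ref{lem:entropy} imply $(\dot q^+_x)^2+(\dot q^-_x)^2\le2\tau K_2$ for every $x\in V$.
Hence $\Delta^2\le4\tau K_2\le4\tau\eta\Delta$, that is, $\Delta\le1/s$.
The first condition of closeness now follows from \eqref{eq:kkt}, and the second from \eqref{eq:stable}.
\end{proof}

The output of Algorithm~\ref{alg:main} is a function of the transcript of all samples $(\hat\pi,\hat\nu)$, and each price matrix is a function of the earlier samples.
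Fix two neighboring datasets, in either order, and let $L$ be the likelihood ratio of the transcript.
Conditioned on any prefix, Lemmas~\ref{lem:poisson} and~\ref{lem:stable} bound the $s$-th moment of the next factor of $L$ by $e^{3s/w}=e^{1/\Lambda^2}$.
There are at most $\Lambda^3$ calls, so $\E[L^s]\le e^\Lambda$ under the first dataset.
By Markov's inequality,
\[
\Pr[L>e^\epsilon]\le e^{\Lambda-s\epsilon}=e^{-\Lambda}\le\delta/2~.
\]
Therefore, the algorithm is $(\epsilon,\delta/2)$-differentially private.

\subsection{Proof of Theorem~\ref{thm:algorithm} (approximation)}

\subsubsection{From fits to certificates}

The purpose of the cost classes is to turn a bound on the size of $\nu$ into a bound on its cost.

\begin{lemma}\label{lem:classes}
If $\pi,\nu$ are concatenations of $(h,z)$-fits of all the cost classes of $Z$, then
\[
\pm\big(\Sigma(A)-\Sigma(\pi)\big)\preceq\Sigma(\nu)+\Lambda hI\qquad\text{and}\qquad
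\ip Z{\Sigma(\nu)}\le2\rho\ip Z{\Sigma(A)}+1+2z~.
\]
\end{lemma}

\begin{proof}
The first claim follows by summing over the classes.
If $x$ is in class $i$, denoted $V_i$, then $\ip Z{W_x}\le2^{-i}\le2\ip Z{W_x}+1/n$.
So
\[
\ip Z{\Sigma(\nu)}\le\sum_i2^{-i}\big(\rho|A_{V_i}|+z\big)\le\rho\big(2\ip Z{\Sigma(A)}+|A|/n\big)+2z~.\qedhere
\]
\end{proof}

The sampling error is controlled by a matrix Chernoff bound, which we prove in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:chernoff}
Let $\hat m$ be a $w$-sample of $m$, and let $\kappa\in(0,1]$ and $u>0$.
With probability at least $1-2de^{-u}$, we have
$\pm(\Sigma(\hat m)-\Sigma(m))\preceq\kappa\Sigma(m)+(wu/\kappa)I$.
\end{lemma}

\begin{lemma}\label{lem:oracle}
Algorithm~\ref{alg:oracle} returns a $\xi$-certificate with probability at least $1-4de^{-2\Lambda}$.
\end{lemma}

\begin{proof}
Note that $\Lambda\cdot2\Lambda/\eta=\xi$. By Lemmas~\ref{lem:fit} and~\ref{lem:classes},
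\begin{equation}\label{eq:fit}
\pm\big(\Sigma(A)-\Sigma(\pi)\big)\preceq\Sigma(\nu)+\xi I~,\qquad\ip Z{\Sigma(\nu)}\le2\rho\ip Z{\Sigma(A)}+3~.
\end{equation}
Apply Lemma~\ref{lem:chernoff} with $\kappa=\rho$ and $u=2\Lambda$, for which $wu/\kappa\le\xi$.
With the stated probability, both $m=\pi$ and $m=\nu$ satisfy $\pm(\Sigma(\hat m)-\Sigma(m))\preceq\rho\Sigma(m)+\xi I$.
As $\rho\le\frac12$, this implies
\[
\Sigma(m)\preceq2\Sigma(\hat m)+2\xi I~,\qquad\Sigma(\hat m)\preceq2\Sigma(m)+\xi I~.
\]
The first condition of a certificate holds because
\[
\pm(\Sigma(A)-C)\preceq\Sigma(\nu)+\rho\Sigma(\pi)+2\xi I\preceq2\Sigma(\hat\nu)+2\rho\Sigma(\hat\pi)+5\xi I\preceq Y-I~.
\]
For the second, \eqref{eq:fit} gives $\Sigma(\pi)\preceq\Sigma(A)+\Sigma(\nu)+\xi I$, and thus
\[
Y\preceq4\Sigma(\nu)+4\rho\Sigma(\pi)+9\xi I\preceq6\Sigma(\nu)+4\rho\Sigma(A)+11\xi I~.
\]
So $\ip ZY\le16\rho\ip Z{\Sigma(A)}+18+11\xi$, which suffices since $\xi\ge4$.
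\end{proof}

\subsubsection{From certificates to a spectral approximation}

The following lemma allows us to take geometric means of error bars. Its proof is in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:mean}
Let $R\succ0$. If $\pm E\preceq I$ and $\pm E\preceq R$, then $\pm E\preceq R^a$ for all $a\in[0,1]$.
\end{lemma}

\begin{lemma}\label{lem:phase}
Consider a phase in which $\Sigma(A)+(\xi/\rho)I\preceq S$ and all calls return $\xi$-certificates.
Then every point of $A+[0,1/N]^U$ is feasible in line~\ref{line:sdp}, and every feasible $B$ satisfies
\[
\pm\big(\Sigma(B)-\Sigma(A)\big)\preceq128\rho S~.
\]
\end{lemma}

\begin{proof}
Adding a point of $[0,1/N]^U$ to $A$ adds a matrix between $0$ and $I$ to $\Sigma(A)$.
So the first claim follows from the definition of a certificate and $\xi/\rho\ge1$.

Fix a feasible $B$, and let
\[
D=\tfrac12S^{-1/2}\big(\Sigma(B)-\Sigma(A)\big)S^{-1/2}~,\qquad\tilde Y_t=S^{-1/2}Y_tS^{-1/2}~.
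\]
Since both $A$ and $B$ are feasible, $\pm D\preceq I=P_0$ and $\pm D\preceq\tilde Y_t$ for all $t$.
If $\pm D\preceq P_t$, then Lemma~\ref{lem:mean}, applied to $E=P_t^{-1/2}DP_t^{-1/2}$ and $R=R_t$, shows that $\pm D\preceq P_{t+1}$.
By induction, $\pm D\preceq P_t$ for all $t$.

It remains to show that $P_t$ becomes small.
By the Lieb--Thirring inequality,
\[
\tr P_{t+1}^\Lambda\le\tr\big(P_t^{\Lambda/2}R_tP_t^{\Lambda/2}\big)=\ip{P_t^{\Lambda-1}}{\tilde Y_t}=\ip{S^{-1/2}P_t^{\Lambda-1}S^{-1/2}}{Y_t}~.
\]
The certificate satisfies $\ip{Z_t}{Y_t}\le16\rho\ip{Z_t}{\Sigma(A)+(\xi/\rho)I}\le16\rho\ip{Z_t}S$.
This inequality is homogeneous in $Z_t$, so
\[
\tr P_{t+1}^\Lambda\le16\rho\tr P_t^{\Lambda-1}~.
\]
Let $\phi_t=(\frac1d\tr P_t^\Lambda)^{1/\Lambda}$.
By the power mean inequality, $\phi_{t+1}^\Lambda\le16\rho\,\phi_t^{\Lambda-1}$, or equivalently,
\[
\ln\frac{\phi_{t+1}}{16\rho}\le\Big(1-\frac1\Lambda\Big)\ln\frac{\phi_t}{16\rho}~.
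\]
Initially the logarithm equals $\ln(50/\gamma)\le\Lambda$.
At $t=\Lambda^2$ it is therefore at most $\Lambda e^{-\Lambda}\le\ln2$, and we have $\|P_t\|\le d^{1/\Lambda}\phi_t\le64\rho$.
Thus $\pm D\preceq64\rho I$, as desired.
\end{proof}

\begin{lemma}\label{lem:outer}
If all calls return $\xi$-certificates, then the output $B$ of Algorithm~\ref{alg:main} is such that $\Sigma(B)$ is a $(\gamma,384\xi)$-approximation.
\end{lemma}

\begin{proof}
We show by induction that at the start of phase $j$,
\[
\Sigma(A)+\mu_jI\preceq S\preceq3\big(\Sigma(A)+\mu_jI\big)~.
\]
This holds for $j=0$ because $\Sigma(A)\preceq nI\preceq\mu_0I$.
If it holds for $j$, then Lemma~\ref{lem:phase} applies since $\mu_j\ge\xi/\rho$, and it gives
\begin{equation}\label{eq:phase}
\pm\big(\Sigma(B)-\Sigma(A)\big)\preceq384\rho\big(\Sigma(A)+\mu_jI\big)~.
\end{equation}
As $768\rho\le\frac12$, the right-hand side is at most $\frac12(\Sigma(A)+\mu_{j+1}I)$.
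So the next matrix $S=2(\Sigma(B)+\mu_{j+1}I)$ satisfies the claim for $j+1$.
The lemma is \eqref{eq:phase} for $j=J$.
\end{proof}

By Lemma~\ref{lem:oracle} and the union bound, all calls succeed except with probability $4d\Lambda^3e^{-2\Lambda}\le\beta/2$.
Lemma~\ref{lem:outer} then gives $\lambda=384\xi=O(\Lambda^4/\gamma\epsilon)$.

\subsection{Proof of Theorem~\ref{thm:algorithm} (running time)}

We work in the usual model with real arithmetic, matrix functions and Poisson sampling.
When the calls succeed, the feasible region in line~\ref{line:sdp} contains a cube of side $1/N$, so the ellipsoid method~\cite{GLS88} finds a feasible point in polynomial time.

It remains to account for minimizing $F$ only approximately.
The bound $F\le\Lambda(n+1)$ confines the minimizer to the box $[0,3\Lambda n]^{2|V|}$, on which $F$ is $\frac1{3\Lambda n}$-strongly convex.
Hence, the ellipsoid method finds it up to $\ell_1$ distance $\zeta=\delta\beta/(100\Lambda^4)$ in polynomial time.
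The $w$-samples of two vectors at distance $\zeta$ can be coupled to agree except with probability $\zeta/w\le\zeta$.
We solve at most $\Lambda^4$ programs, so on every dataset the output distribution changes by at most $\delta\beta/100$ in total variation.
The unused halves of $\delta$ and $\beta$ absorb this change.
This completes the proof of Theorem~\ref{thm:algorithm}.

\section{Hardness (Theorem~\ref{thm:hardness})}
\label{sec:hardness}

Like the hardness result in~\cite{HZ18}, ours is a reduction from releasing one-way marginals.
For a table $D\in\{\pm1\}^{b\times k}$, let $\bar D$ be the average of its rows.
Two tables are neighbors if they differ in one row.

\begin{theorem}[Special case of Theorem 1.1 of~\cite{SU17}]\label{thm:su}
There is a constant $c_0\in(0,1]$ such that the following holds for $\epsilon\le2$ and $2^{-c_0\epsilon b}\le\delta\le b^{-3/2}$.
If $\mathcal M:\{\pm1\}^{b\times k}\to[-1,1]^k$ is $(\epsilon,\delta)$-differentially private and $\E\|\mathcal M(D)-\bar D\|_1\le k/10$ for all $D$, then $b\ge c_0\sqrt{k\ln(1/\delta)}/\epsilon$.
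\end{theorem}

Let $G=\lceil\gamma^{-2}\rceil$ and $U=[G]\times\{\pm1\}^k$.
The matrix of record $(g,\sigma)$ is $vv^\top$, where $v\in\R^{1+Gk}$ is the unit vector
\[
v=\tfrac1{\sqrt2}\Big(e_0+\tfrac1{\sqrt k}\,e_g\otimes\sigma\Big)~.
\]

\begin{lemma}\label{lem:reduction}
Suppose that for $n=Gb$ there is an algorithm as in Theorem~\ref{thm:hardness} with $\lambda\le b/(2000\gamma)$.
Then there is a $(2\epsilon,4\delta)$-differentially private $\mathcal M:\{\pm1\}^{b\times k}\to[-1,1]^k$ with $\E\|\mathcal M(D)-\bar D\|_1\le k/10$ for all $D$.
\end{lemma}

\begin{proof}
Given tables $D_1,\dots,D_G$, form the dataset $A$ that has a record $(g,\sigma)$ for every row $\sigma$ of $D_g$.
The entry $(0,0)$ of $\Sigma(A)$ is $Gb/2$.
The rest of column $0$ is the vector $y=\frac b{2\sqrt k}(\bar D_1,\dots,\bar D_G)$.
The remaining principal submatrix is block diagonal with blocks of trace $b/2$, so its norm is at most $b/2$.

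Let $\hat y$ be the corresponding part of the output $\hat\Sigma$.
If $\pm E\preceq Y$, then $(v^\top Ev')^2\le(v^\top Yv)(v'^\top Yv')$ for all $v,v'$.
Take $E=\hat\Sigma-\Sigma(A)$, $Y=\gamma\Sigma(A)+\lambda I$, $v=e_0$, and a unit vector $v'\perp e_0$.
When the algorithm succeeds, we get
\[
\|\hat y-y\|_2^2\le(\gamma Gb/2+\lambda)(\gamma b/2+\lambda)~.
\]
Let $\hat D_g$ be block $g$ of $2\sqrt k\,\hat y/b$, clipped to $[-1,1]^k$. Then
\[
\frac1{Gk}\sum_g\|\hat D_g-\bar D_g\|_2^2\le\Big(\gamma+\frac{2\lambda}{Gb}\Big)\Big(\gamma+\frac{2\lambda}b\Big)\le1.001\,(\gamma^2+0.001)<0.04^2~.
\]
By Cauchy--Schwarz, and adding $\frac1{50}\cdot2k$ for the failure event, $\frac1G\sum_g\E\|\hat D_g-\bar D_g\|_1\le0.08k$.

Now fix any distribution over tables.
Given $D$, place it at a uniformly random position $g$, fill the other positions with independent draws from the distribution, and output $\hat D_g$.
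Changing a row amounts to one removal and one addition, so this is $(2\epsilon,4\delta)$-differentially private.
Its expected error is at most $0.08k$ when $D$ is also drawn from the distribution.
There are finitely many tables, and mixtures of private algorithms are private.
So by the minimax theorem, a single algorithm has expected error at most $k/10$ on every table.
\end{proof}

To prove Theorem~\ref{thm:hardness}, take $b=\lfloor c_0\sqrt{k\ln(1/\delta)}/4\epsilon\rfloor$.
Since $\ln(1/\delta)\le ck$, we have $b\le k/\epsilon$ and $\epsilon b\ge c_0\ln(1/\delta)/(4\sqrt c)-1$.
Also $\delta\le\frac1{16}$.
For a small enough $c$, it follows that $b\ge16$ and $2^{-2c_0\epsilon b}\le4\delta\le4b^{-2}\le b^{-3/2}$.
If $\lambda\le b/(2000\gamma)$, then Lemma~\ref{lem:reduction} and Theorem~\ref{thm:su} give
\[
b\ge\frac{c_0\sqrt{k\ln(1/4\delta)}}{2\epsilon}\ge\frac{c_0\sqrt{k\ln(1/\delta)}}{2\sqrt2\,\epsilon}~,
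\]
which contradicts the choice of $b$.
Hence $\lambda>b/(2000\gamma)$.

\section{Purely private certificate oracle}
\label{sec:pure}

In this section we keep Algorithm~\ref{alg:main} and replace its oracle, taking $\delta=1$ in the definition of $\Lambda$.
As in~\cite{BLR13}, the new oracle selects a coarse synthetic dataset by the exponential mechanism.
It then covers the remaining error in several steps, each of which halves what is left.
This gives pure privacy, at the price of an extra factor $1/\gamma$, more logarithms, and a search over exponentially many candidates.

The parameters are
\[
\kappa=\frac\rho{80}~,\quad\epsilon_1=\frac\epsilon{2\Lambda^4}~,\quad w=\frac{2\ln(2N)}{\kappa\epsilon_1}~,\quad h_0=\frac{w\Lambda}\kappa~,\quad a=\frac{6\Lambda}{\epsilon_1}~.
\]
Fix a cost class $V$, and let $\mathcal G=(w\mathbb Z_{\ge0})^V$.
To \emph{select with score $r$} means to sample $g\in\mathcal G$ with probability proportional to $\exp\big(-\frac{\epsilon_1}2(r(g)+2\kappa|g|)\big)$.
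Define the residual
\[
r_i(\pi,\nu)=\min\Big\{|f|\;:\;f\in\R^V_{\ge0},\ \pm\big(\Sigma(A_V)-\Sigma(\pi)\big)\preceq\Sigma(\nu+f)+(i+1)h_0I\Big\}~.
\]
It is finite because $f=A_V+\pi$ is feasible.
In each class, the oracle proceeds as follows.
\begin{enumerate}
\item Select $\pi$ with score $r_0(\cdot,0)$, and let $\nu^0=0$.
\item For $i=1,\dots,\Lambda$, select $g^i$ with score $r_i(\pi,\nu^{i-1}+\cdot)$, and let $\nu^i=\nu^{i-1}+g^i$.
\end{enumerate}
It concatenates the pairs $(\pi,\nu^\Lambda)$ into $(\pi,\nu)$, and returns $C=\Sigma(\pi)$ and $Y=\Sigma(\nu)+(\Lambda h+1)I$, where $h=(\Lambda+1)h_0+4a$.

\subsection{Proof of Theorem~\ref{thm:pure} (privacy)}

If a record $y\in V$ is added or removed, a feasible $f$ stays feasible after we increase $f_y$ by $1$.
So the scores change by at most $1$ in the class of $y$, and do not change elsewhere.
By Lemma~\ref{lem:em}, each call is $(\Lambda+1)\epsilon_1$-differentially private.
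The total over at most $\Lambda^3$ calls is at most $\epsilon$.

\subsection{Proof of Theorem~\ref{thm:pure} (approximation)}

\begin{lemma}\label{lem:select}
With probability at least $1-2e^{-3\Lambda}$, a selection with score $r\ge0$ returns $g$ such that
$r(g)+\kappa|g|\le\min_{g^*\in\mathcal G}\big(r(g^*)+2\kappa|g^*|\big)+a$.
\end{lemma}

\begin{proof}
By the choice of $w$, we have $\sum_{g}e^{-\epsilon_1\kappa|g|/2}=\sum_g(2N)^{-|g|/w}\le(1-\frac1{2N})^{-N}\le2$.
So the total weight of the candidates that violate the claim is at most $2e^{-\epsilon_1a/2}=2e^{-3\Lambda}$ times the weight of the minimizer $g^*$.
\end{proof}

There are at most $2\Lambda^5$ selections, and $4\Lambda^5e^{-3\Lambda}\le\beta$.
We may therefore assume that all of them satisfy Lemma~\ref{lem:select}.

\begin{lemma}\label{lem:purefit}
The pair $(\pi,\nu^\Lambda)$ is an $(h,3\Lambda a/\kappa)$-fit of $V$.
\end{lemma}

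\begin{proof}
Every $f\in\R^V_{\ge0}$ has a \emph{rounding}, i.e., some $g^*\in\mathcal G$ with
\[
|g^*|\le2|f|\qquad\text{and}\qquad\pm\big(\Sigma(g^*)-\Sigma(f)\big)\preceq\kappa\Sigma(f)+h_0I~.
\]
Indeed, a $w$-sample of $f$ violates the first condition with probability at most $\frac12$ by Markov's inequality.
It violates the second with probability at most $2de^{-\Lambda}<\frac12$ by Lemma~\ref{lem:chernoff}.

Let $\varrho_i=r_i(\pi,\nu^i)$.
A rounding of $A_V$ has score at most $\kappa|A_V|$ in the first selection, so Lemma~\ref{lem:select} gives $\varrho_0\le5\kappa|A_V|+a$.
For $i\ge1$, let $f$ attain $\varrho_{i-1}$, and let $g^*$ be a rounding of $2f$.
Then $\Sigma(f)\preceq\Sigma(g^*)+h_0I$, so $g^*$ has score $0$ in step $i$.
Since $|g^*|\le4\varrho_{i-1}$, we get
\[
\varrho_i+\kappa|g^i|\le8\kappa\varrho_{i-1}+a~.
\]
As $\kappa\le\frac1{16}$, this implies $\varrho_i\le2^{-i}\varrho_0+2a$ and $|g^i|\le8\varrho_{i-1}+a/\kappa$.
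Summing over $i$,
\[
|\nu^\Lambda|\le16\varrho_0+16\Lambda a+\Lambda a/\kappa\le\rho|A_V|+3\Lambda a/\kappa~.
\]
Finally, $\varrho_\Lambda\le4a$, so the vector $f$ attaining it has $\Sigma(f)\preceq4aI$.
This gives the matrix inequality of a fit.
\end{proof}

By Lemmas~\ref{lem:classes} and~\ref{lem:purefit}, the oracle returns $\xi$-certificates for
\[
\xi=\Lambda h+3\Lambda a/\kappa+1=O(\Lambda^8/\gamma^2\epsilon)~.
\]
Theorem~\ref{thm:pure} follows from Lemma~\ref{lem:outer}.

\appendix
\section{Missing proofs in Section~\ref{sec:algorithm}}
\label{sec:missing}

For $0\preceq W\preceq I$ and real $\theta$, convexity of the exponential gives
\begin{equation}\label{eq:chord}
e^{\theta W}\preceq I+(e^\theta-1)W~.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:entropy}}

The claim is trivial if $W=0$, so assume $q,q'>0$ and let $\theta=\ln(q/q')$.
Apply Klein's inequality to $X$ and $\exp(\log X'+\theta W)$, and then the Golden--Thompson inequality and \eqref{eq:chord}:
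\[
\ip X{\log X-\log X'}-\theta q\ge\tr X-\tr e^{\log X'+\theta W}\ge\tr X-\tr X'-(q-q')~.
\]
Adding the same inequality with $X$ and $X'$ exchanged gives
\[
\ip{X-X'}{\log X-\log X'}\ge(q-q')\ln(q/q')~.
\]
The lemma follows because $|\ln(q/q')|\ge|q-q'|/\max\{q,q'\}$.

\subsection{Proof of Lemma~\ref{lem:poisson}}

Let $m,m'$ be the two vectors, and let $\theta_x=\ln(m_x/m'_x)$.
Coordinate $x$ contributes a factor $\exp\big((\theta_x\hat m_x-m_x+m'_x)/w\big)$ to the likelihood ratio.
By the moment generating function of the Poisson distribution,
\[
w\ln\E\big[(Q/Q')^s\big]=\sum_x\Big(m_x\big(e^{s\theta_x}-1-s\theta_x\big)+s\big(m_x\theta_x-m_x+m'_x\big)\Big)~.
\]
Since $|s\theta_x|\le1$, the first term of summand $x$ is at most $s^2m_x\theta_x^2$.
Since $|\theta_x|\le\frac12$, we have $|m_x-m'_x|\ge\min\{m_x,m_x'\}|\theta_x|\ge m_x|\theta_x|/2$.
So the first term is at most $2s^2(m_x-m'_x)\theta_x$.
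The second term is at most $s(m_x-m'_x)\theta_x$, because $m'_x\theta_x\le m_x-m'_x$.
By closeness, the sum is at most $(2s^2+s)/s\le3s$.

\subsection{Proof of Lemma~\ref{lem:chernoff}}

Let $\theta\in\{\kappa,-\kappa\}$.
By the Poisson moment generating function and \eqref{eq:chord},
\[
\log\E e^{\theta\hat m_xW_x/w}=\frac{m_x}w\big(e^{\theta W_x}-I\big)\preceq(\theta+\theta^2)\frac{m_x}wW_x~.
\]
Apply Fact~\ref{fact}(4) to the matrices $\theta\hat m_xW_x/w$ and the deterministic matrix $-(\theta+\theta^2)\Sigma(m)/w$.
As $\tr\exp$ is monotone, we get
\[
\E\tr\exp\Big(\frac1w\Big(\theta\big(\Sigma(\hat m)-\Sigma(m)\big)-\kappa^2\Sigma(m)\Big)\Big)\le d~.
\]
By Markov's inequality, the largest eigenvalue of the exponent exceeds $u$ with probability at most $de^{-u}$.
A union bound over the two signs proves the lemma.

\subsection{Proof of Lemma~\ref{lem:mean}}

The matrix function $\Phi(z)=R^{-z/2}ER^{-z/2}$ is analytic, and it is bounded on the strip $0\le\operatorname{Re}z\le1$.
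Imaginary powers of $R$ are unitary, so $\|\Phi(z)\|$ depends only on $\operatorname{Re}z$.
By assumption, $\|\Phi(0)\|\le1$ and $\|\Phi(1)\|\le1$.
Applying Hadamard's three lines theorem to $v^\top\Phi(z)v'$ for all unit vectors $v,v'$ shows that $\|\Phi(a)\|\le1$, which means $\pm E\preceq R^a$.

\end{document}
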